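# Belief propagation is optimal among polynomials of sublinear degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that polynomials of degree $o(n)$ cannot beat belief propagation with vanishing side information. This holds in every sparse random factor model with finite alphabets and a strictly positive noise channel, and in the sparse stochastic block model. For generic block models it determines the limiting low-degree mean squared error exactly. A channel comparison transfers the lower bound to dense models with general noise. For truth-or-Haar synchronization over $\mathbb Z/q$, we obtain the exact optimal error for all degrees $\log n\ll D\ll n$.

## 1. Introduction

Chen and Kunisky [CK] computed the asymptotic error of rounded multi-frequency spectral algorithms for group synchronization. Behind their work lies a more basic question: what is the smallest error that an efficient algorithm can achieve?

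Statistical physics predicts a single answer for synchronization, community detection and related problems [DKMZ, PWBM]. It is the error of belief propagation (BP), or of its dense limit, approximate message passing (AMP), started from an infinitesimal amount of information. The standard rigorous version of this prediction replaces efficient algorithms by low-degree polynomials [HS, ScW].

### 1.1 Previous results

* **Sparse models.** Sohn and Wein [SoW] proved that, below the Kesten–Stigum threshold, polynomials of degree $n^c$ cannot beat trivial estimation in the block model, for some $c>0$. Hardness for time $\exp(n^{0.99})$ is known assuming a conjecture [DHSS]. These results do not address the optimal error once nontrivial estimation is possible.
* **The rank-one Gaussian spiked Wigner model.** AMP was proved optimal at constant degree by Montanari and Wein [MW], and at degree $o(n^{1/60})$ by Li [Li1]. Fu, Jones, Sohn and Wein [FJSW] reached degree $o(n)$ under a stability condition, for all subgaussian priors.
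* **Multi-frequency synchronization.** Known lower bounds concern the regime below the spectral threshold. They address testing [Ku, KBK] or assume a conjecture [Li2].

To my knowledge, no low-degree optimality theorem for the error of BP on sparse random graphs was known.

### 1.2 Sparse models

Fix a finite set $\Sigma$ of size $q\ge2$ and a law $\pi>0$ on it. Throughout, the spins $x_1,\dots,x_n$ are i.i.d. with law $\pi$. The target is $\psi(x_1,\dots,x_\ell)$ for a fixed $\psi:\Sigma^\ell\to\mathbb R$, and
$$\mathrm{MMSE}_D(\psi)=\inf_{\deg f\le D}\mathbb E(\psi-f)^2 .$$

**The factor model.** Fix $k\ge2$ and $\alpha>0$. A hypergraph $G$, independent of $x$, contains each $k$-subset of $[n]$ independently with probability $\alpha(k-1)!/n^{k-1}$. Each hyperedge is ordered uniformly at random. We observe $G$ and conditionally independent labels
$$y_e\sim K(\cdot\mid x_e)\quad(e\in G),\qquad z_v\sim K_0(\cdot\mid x_v)\quad(v\in[n]),$$
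with values in finite sets. We assume that $K>0$ everywhere, and that some output $z_0$ has $K_0(z_0\mid a)>0$ for all $a$. The channel $K_0$ may be trivial. Examples include sparse synchronization, noisy $k$-XOR and noisy planted constraint satisfaction.

A function has *degree at most $D$* if, for each value of $G$, it is a sum of functions of at most $D$ labels each. Its dependence on $G$ is unrestricted.

**The BP error.** The local limit is a tree with root $o$. Each vertex has $\mathrm{Poisson}(\alpha)$ child hyperedges, in each of which it takes a uniform position alongside $k-1$ new children. Spins and labels are drawn as above.

Let $T_h$ consist of the tree to depth $h$, its edge labels, and the $z_v$ at depths less than $h$. Put
$$m_h=\big(\mathbb P(x_o=a\mid T_h)\big)_{a\in\Sigma},\qquad Q_h=\mathbb E\,m_hm_h^{\top},\qquad Q_{\rm BP}=\lim_hQ_h .$$
More information increases such matrices in the positive semidefinite order $\preceq$, so the limit exists. Define
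$$\mathcal E_\psi(Q)=\mathbb E\psi^2-\langle\psi,Q^{\otimes\ell}\psi\rangle .$$
This is nonincreasing in $Q\succeq 0$. The value $\mathcal E_\psi(Q_h)$ is the Bayes error given $\ell$ independent copies of $T_h$, which is the limiting error of $h$ rounds of BP.

A *hint* at $v$ equals $x_v$ with probability $1/2$ and is otherwise uniform on $\Sigma$. Let $Q_{\rm BP}(t)$ be the matrix obtained when each vertex also receives a hint with probability $t$. Put $Q_+=\lim_{t\downarrow0}Q_{\rm BP}(t)$.

**Theorem 1.** For every $\psi$ and $\varepsilon>0$ there is $\delta>0$ such that, for all large $n$,
$$\mathrm{MMSE}_{\delta n}(\psi)\ge\mathcal E_\psi(Q_+)-\varepsilon. \tag{1}$$
Conversely, if $D\to\infty$ then
$$\limsup_n\mathrm{MMSE}_D(\psi)\le\mathcal E_\psi(Q_{\rm BP}). \tag{2}$$

**The block model.** Here each edge $ij$ is present independently with probability $W(x_i,x_j)/n$, where $W$ is symmetric with positive entries. Vertex labels $z_v$ are allowed as above. Degree means ordinary polynomial degree in the adjacency entries and the indicators of the labels. Define $Q_{\rm BP}$ and $Q_+$ from the tree in which a vertex of spin $a$ has $\mathrm{Poisson}(\pi_bW(a,b))$ children of spin $b$.

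**Theorem 2.**

(a) Both (1) and (2) hold for the block model.

(b) In each of the following cases $Q_+=Q_{\rm BP}$, so $\mathrm{MMSE}_D(\psi)\to\mathcal E_\psi(Q_{\rm BP})$ whenever $1\ll D\ll n$:

* each spin is revealed with probability $\rho\in[0,1)$, and $\rho$ lies outside a countable set;
* there are no vertex labels, $W=dW_0$, the $q$ communities have distinct expected degrees, and $d$ lies outside a countable set.

(c) Suppose there are no vertex labels and all communities have expected degree $d$. Let $\lambda$ be the second largest absolute eigenvalue of $(\pi_bW(a,b)/d)_{a,b}$. If $d\lambda^2<1$, then $\mathrm{MMSE}_D(\psi)\to\operatorname{Var}\psi$ for every $D=o(n)$.

### 1.3 Dense models

Now we observe conditionally independent $Y_{ij}\sim P^n_{x_ix_j}$ for all $i<j$. A function has degree at most $D$ if it is a sum of square-integrable functions of at most $D$ of the $Y_{ij}$.

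Assume the laws $P^n_u$, $u\in\Sigma^2$, have finite mutual $\chi^2$-divergences. Assume also that, for every $u$ and every zero-sum $c\in\mathbb R^{\Sigma\times\Sigma}$,
$$n\int\Big(\sum_vc_v\frac{dP^n_v}{dP^n_u}\Big)^2dP^n_u\longrightarrow I(c), \tag{3}$$
where $I$ does not depend on $u$ and $I(c)=I(c^\top)$. This covers Gaussian spiked models of any fixed rank with finitely supported priors, block models of growing degree, and truth-or-Haar synchronization.

Let $Q=\mathbb E\,mm^\top$, where $m$ is a random probability vector with mean $\pi$. Choose vectors $(\mathbf v_a)_{a\in\Sigma}$ with
$$\Big|\sum_ac_a\mathbf v_a\Big|^2=\mathbb E\,I(cm^\top)\quad\text{for all zero-sum }c\in\mathbb R^\Sigma.$$
The right side depends only on $Q$. Let $m'$ be the posterior of $x\sim\pi$ given $\mathbf v_x+N(0,\mathrm{Id})$ and, with probability $t$, a hint. The *state evolution* map is $F_t(Q)=\mathbb E\,m'm'^\top$. Put
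$$Q^{\rm SE}(t)=\lim_hF_t^h(\pi\pi^\top),\qquad Q_+^{\rm SE}=\lim_{t\downarrow0}Q^{\rm SE}(t).$$

**Theorem 3.** Under (3), the bound (1) holds with $Q_+^{\rm SE}$ in place of $Q_+$.

In the synchronization model of [CK], the spins are uniform on $\mathbb Z/q$. The observation $Y_{ij}$ equals $x_i-x_j$ with probability $\theta/\sqrt n$ and is otherwise uniform. Write
$$\mathrm{MMSE}_D=\sum_y\mathrm{MMSE}_D(\mathbf 1\{x_1-x_2=y\}).$$
With $m$ the posterior of a uniform $x$ given $\sqrt{q\gamma}\,e_x+N(0,\mathrm{Id}_q)$, define
$$\mathcal S(\gamma)=\frac{q\,\mathbb E|m|^2-1}{q-1},\qquad s_*(\theta)=\inf\{s\in(0,1]:\mathcal S(\theta^2s)<s\}.$$
The function $\mathcal S$ is continuous, strictly increasing and less than $1$, and $\mathcal S(\gamma)=\gamma+o(\gamma)$ at $0$. Hence $s_*$ is nondecreasing, zero for $\theta<1$, and positive for $\theta>1$.

**Theorem 4.** If $s_*$ is continuous at $\theta$, which excludes at most countably many values, and $\log n\ll D\ll n$, then
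$$\mathrm{MMSE}_D\longrightarrow(1-1/q)\big(1-s_*(\theta)^2\big).$$
The lower bound holds for every $\theta$.

For every $\theta>1$, this value is strictly smaller than the squared error of the entrywise multi-frequency spectral estimators of [CK]. See the end of Section 7.

**Scope.** These are unconditional theorems about polynomials, not about all efficient algorithms. Continuous spins and hard constraints are not covered. For block models with equal degrees, above the Kesten–Stigum threshold and without side information, I prove (1) but no matching upper bound.

### 1.4 Method

Call the BP residual at a vertex a *particle*. Exploring further into the graph rewrites one particle as a combination of terms containing zero, one or several new particles. We show that this branching is subcritical in a suitable norm, and remains so until a positive fraction of the graph has been explored. The size of the degree enters only once: a product of more than $kD$ particles is orthogonal to every function of degree $D$.

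The dual viewpoint is in the spirit of [SoW]. Differentiating in the amount of side information follows [Mo]. Channel universality was proposed for the Bayes error in [LKZ] and developed for low-degree testing in [Ku]. Section 7 adapts the idea in [MNS] of running BP from a weak global estimate.

## 2. Two estimates on the tree

Let $B=\max K(y\mid\mathbf a)/K(y\mid\mathbf a')$, over all outputs and pairs of inputs.

For $1\le R<h$, let $J$ be the set of vertices at depth $R$. For $j\in J$, let $T^j$ be the part of $T_h$ below $j$, including $z_j$ and any hint at $j$. Let $T^{-j}$ be the rest of $T_h$. Define
$$a_j=\max_{\sigma,b,b'}\big|\mathbb P(x_o=\sigma\mid T^{-j},x_j=b)-\mathbb P(x_o=\sigma\mid T^{-j},x_j=b')\big|,$$
and put $\chi_{R,h}=\mathbb E\sum_{j\in J}a_j^2$. The spin $x_j$ enters $T^{-j}$ through a single hyperedge, so
$$\pi_b/B\le\mathbb P(x_j=b\mid T^{-j})\le B\pi_b. \tag{4}$$

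We also need one fact about hints. Let $x\sim p$, let $\hat x$ be a hint, and let $\varphi:\Sigma\to\mathbb R$. Bayes' rule gives
$$\operatorname{Var}\mathbb E[\varphi(x)\mid\hat x]=\sum_b\frac{p_b^2(\varphi(b)-\mathbb E\varphi)^2}{4\,\mathbb P(\hat x=b)}\ge\frac{(\min p)^2}{16}(\max\varphi-\min\varphi)^2. \tag{5}$$

**Lemma 5.** For almost every hint rate $t\in(0,1)$, we have $\sum_{R\ge1}\liminf_{h}\chi_{R,h}<\infty$.

*Proof.* Condition on the shape of the tree and give each vertex its own hint rate. Then $\mathbb E|m_h|^2$ is affine in the rate at $j$. Its slope is $\mathbb E|m^+-m^-|^2\ge0$, where $m^\pm$ are the root posteriors with and without a hint at $j$.

Now average over the shape. Given $T^{-j}$, the event that $j$ is childless and $z_j=z_0$ has probability bounded below. On this event, the posterior of $x_j$ before its hint is bounded below, by (4). So (5) gives
$$\frac d{dt}\mathbb E|m_h|^2\ge c\sum_{1\le R<h}\chi_{R,h},$$
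with $c>0$ independent of $h$ and $t$. Since $0\le|m_h|^2\le1$, integrating over $t$ and applying Fatou's lemma proves the claim. ∎

From here to the end of Section 3, fix such a rate $t$ and absorb the hints into the labels $z_v$. This can only decrease $\mathrm{MMSE}_D$.

Put $C_0=12k(q+1)^2B^3$. By Lemma 5, we may fix $R$ such that $\chi_{R,h}\le1/(8C_0B)$ for infinitely many $h$.

A *type* is a possible value $\tau$ of $T_r$, up to isomorphism. For a function $w$ on types and $h=r+R$, define
$$\Phi_w(T_h)=C_0|m_h-m_r|^2+C_0\sum_{j\in J}a_j^2\,w(T^j)+C_0^{|J|}\sum_{j\ne j'\in J}w(T^j)w(T^{j'}).$$

**Lemma 6.** For every small $\eta>0$ there are $r\ge1$, $w_0>0$ and a function $w$ from types to $[w_0,1]$ with the following properties. First, $\mathbb E\,w(T_r)\le\eta$. Second, only finitely many types have $w(\tau)<1$, and each of them satisfies
$$w(\tau)=w_0+2\,\mathbb E[\Phi_w(T_{r+R})\mid T_r=\tau]. \tag{6}$$

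*Proof.* The generating function of $|J|$ is entire, so $C_R=\mathbb E\,|J|^2C_0^{|J|}$ is finite. Given the unlabelled first $R$ levels, the $T^j$ are independent copies of $T_r$. By (4), $\mathbb E[w(T^j)\mid T^{-j}]\le B\,\mathbb Ew$. Hence, for $w\ge0$,
$$\mathbb E\Phi_w\le C_0\mathbb E|m_{r+R}-m_r|^2+C_0B\chi_{R,r+R}\,\mathbb Ew+C_R(\mathbb Ew)^2 .$$

Let $\eta\le\min\{1,1/(8C_R)\}$. The martingale $m_r$ converges in $L^2$. So we can choose $r$ such that the first term is at most $\eta/8$ and $\chi_{R,r+R}\le1/(8C_0B)$. Take $w_0=\eta/8$ and a finite set $\mathcal F$ of types with $\mathbb P(T_r\notin\mathcal F)\le\eta/8$.

The monotone map
$$w\mapsto\min\{1,\ w_0+\mathbf 1_{\mathcal F^c}+2\,\mathbb E[\Phi_w\mid T_r]\}$$
preserves the condition $\mathbb Ew\le\eta$. Its iterates from $w=0$ increase to a fixed point, which has the stated properties. ∎

## 3. Proof of Theorem 1

### 3.1 A norm on signed measures

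For $O\subseteq[n]$, let $Y_O$ consist of the hyperedges contained in $O$, their labels, and $(z_v)_{v\in O}$. We call the vertices of $O$ *open*. For a signed measure $\nu$ on $\Sigma^O$, write
$$\nu[f]=\sum_x\nu(x)\,\mathbb E[f(Y_O)\mid x].$$
For a measure $\mu\ge0$ and $\nu\ll\mu$, define
$$\|\nu\|_\mu^2=\sup_{\deg f\le D}\big(2\nu[f]-\mu[f^2]\big).$$
This is the squared dual norm of the inner product $\mu[fg]$. The following properties are immediate.

* **(N1)** $\|\cdot\|_\mu$ is a Hilbert seminorm. It is unchanged when the same permutation of $O$ is applied to $\mu$ and $\nu$.
* **(N2)** If $\mu\ge c\mu'$, then $\|\nu\|^2_\mu\le c^{-1}\|\nu\|^2_{\mu'}$.
* **(N3)** If $\mu$ is a probability measure and $|\nu|\le\mu$, then $\|\nu\|_\mu\le1$.
* **(N4)** If $(\mu,\nu)=\sum_ip_i(\mu_i,\nu_i)$ with $p_i\ge0$, then $\|\nu\|_\mu^2\le\sum_ip_i\|\nu_i\|^2_{\mu_i}$.

To *reveal* a set of spins means to apply (N4) to the decomposition according to their values.

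We also use *exploration* from a set $S_0\subseteq O$. In round $i=0,1,\dots$, observe $z_v$ for $v\in S_i$, and observe all hyperedges inside the current open set that meet $S_i$, with their labels. Let $S_{i+1}$ be the other vertices of these hyperedges, and remove $S_i$ from the open set.

Stop after a fixed number of rounds. Let $\omega$ be the outcome, $O_\omega$ the remaining open set, and $S=\bigcup_iS_i$. Three facts hold:

* the likelihood $\mathbb P(\omega\mid x)$ depends only on $x_S$;
* given $\omega$ and $x$, the data $Y_{O_\omega}$ have their original conditional law;
* fixing $\omega$ does not increase the degree of a function.

Therefore, for a probability measure $\mu$,
$$\|\nu\|^2_\mu\le\sum_\omega\mathbb P(\omega)\,\|\nu_\omega\|^2_{\mu_\omega}. \tag{7}$$
Here $\mathbb P(\omega)$ is computed under $\mu$. The measures $\mu_\omega,\nu_\omega$ are obtained by multiplying $\mu,\nu$ by $\mathbb P(\omega\mid x)/\mathbb P(\omega)$ and taking marginals on $O_\omega$.

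### 3.2 Particles and states

Take $r,w_0,w$ from Lemma 6. Let $\partial\tau$ be the set of depth-$r$ vertices of a type $\tau$. A *particle* is a pair $(\tau,\sigma)$ with $\sigma\in\Sigma$. It carries two measures on $\Sigma^{\partial\tau}$:
$$\mu_\tau=\mathbb P(x_{\partial\tau}\in\cdot\mid T_r=\tau),$$
$$\nu_{\tau,\sigma}=\mathbb E\big[(\mathbf 1\{x_o=\sigma\}-m_r(\sigma))\,\mathbf 1\{x_{\partial\tau}\in\cdot\}\mid T_r=\tau\big].$$
The second has total mass zero, and $|\nu_{\tau,\sigma}|\le\mu_\tau$.

A *state* is an open set partitioned into *fresh* vertices, *pinned* vertices with assigned spins, and *blocks*. Block $i$ is identified with $\partial\tau_i$ for some particle $(\tau_i,\sigma_i)$.

The measure $\mu$ of a state is the product of $\pi$ on fresh vertices, point masses on pinned vertices, and $\mu_{\tau_i}$ on the blocks. Its signed measure $\nu$ is the same product with $\nu_{\tau_i,\sigma_i}$ in place of each $\mu_{\tau_i}$. Its *cost* is $n$ minus the number of fresh vertices.

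**Proposition 7.** For every small $\varepsilon_0>0$ there is $\delta>0$ such that, for large $n$ and $D\le\delta n$, every state satisfies
$$\|\nu\|_\mu^2\le e^{\varepsilon_0\,\mathrm{cost}}\prod_iw(\tau_i).$$

*Proof.* Let $A$ be the supremum over states of the ratio of the left side to the right side. A state with $\nu\ne0$ has nonempty blocks, and so at most $n$ particles. Thus $A<\infty$ by (N3). We show that $A\le\max\{1,A/2\}$, which forces $A\le1$.

A particle with $w(\tau)=1$ can be removed by revealing its block, since $|\nu_{\tau,\sigma}|\le\mu_\tau$. This leaves the cost unchanged. So it suffices to bound the ratio when all particles have $w(\tau_i)<1$. If there are no particles, the ratio is at most $1$.

Let $\delta_0>0$ be a small constant, chosen in Step 7.

**Step 1: states of cost at least $\delta_0n$.** The hypergraph is independent of $x$. Hence $\mathbb E[f\mid x]$ is a sum of functions of at most $kD$ spins each. If there are more than $kD$ particles, each summand misses some block. That block's signed measure has mass zero, so $\|\nu\|_\mu=0$.

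Otherwise the ratio is at most $w_0^{-kD}e^{-\varepsilon_0\delta_0n}$. This is at most $1$ when $\delta$ is small.

**Step 2: exploration.** Now suppose the cost is less than $\delta_0n$. Let $(\tau,\sigma)$ be the first particle, and put
$$A_1=Ae^{\varepsilon_0\,\mathrm{cost}}\prod_{i\ge2}w(\tau_i).$$
We must show $\|\nu\|^2_\mu\le A_1w(\tau)/2$.

Explore for $R$ rounds from the first block. Fix a large constant $M$. Call $\omega$ *regular* if $|S|\le M$ and each hyperedge found in round $i$ consists of one vertex of $S_i$ and $k-1$ new fresh vertices, shared with no other hyperedge of that round. A regular outcome extends $\tau$ to a labelled tree $T$ of depth $h=r+R$.

Two estimates hold uniformly over the states under consideration, because $\tau$ ranges over a finite set.

* The size $|S|$ is dominated by $R$ generations of a binomial branching process. So each of its exponential moments is bounded uniformly in $n$.
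* For each of the finitely many possible $T$, the probability of a regular outcome with tree $T$ tends to $\mathbb P(T_h=T\mid T_r=\tau)$ as $\delta_0\to0$ and $n\to\infty$. For the shape this is the Poisson limit of binomials. Given a regular shape, the spins and labels have exactly their law on the tree.

In particular, irregular outcomes have arbitrarily small probability if $M$ is large, $\delta_0$ is small and $n$ is large.

For irregular $\omega$, reveal all spins in $S$ and in every block meeting $S$. Each resulting pair has the form $(\mu',c\nu')$, where $(\mu',\nu')$ is a state and $|c|\le1$. The cost rises by at most $|S|$, and we lose the first particle and at most $|S|$ others. For $\varepsilon_0\le1$ this gives
$$\|\nu_\omega\|^2_{\mu_\omega}\le A_1(e/w_0)^{|S|}. \tag{8}$$

**Step 3: decomposition of a regular outcome.** Fix a regular $\omega$ with tree $T$. Let $\Pi$ be the product, over $j\in J$, of the posterior laws of the spins in $T^j$ given $T^j$ alone. Let $p_j$ be the law of $x_j$ under $\Pi$, and put
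$$\xi_{j,b}=\mathbf 1\{x_j=b\}-p_j(b),\qquad w_j=w(T^j).$$

Let $s$ denote the spins at depths less than $R$, and $p(s)$ their posterior given $T$. Let $e$ range over the hyperedges joining depth $R-1$ to depth $R$. Write $j\in e$ for the children in $e$, and $x_{(e)}$ for their spins. The posterior of all spins given $T$ is $p(s)Z^s\,\Pi$, where
$$Z^s=\prod_eZ^s_e,\qquad Z_e^s=\frac{K(y_e\mid s,x_{(e)})}{\mathbb E_\Pi K(y_e\mid s,x_{(e)})}\in[1/B,B].$$
Define two functions of $x_J$:
$$Z=\sum_sp(s)Z^s,\qquad N=\sum_sp(s)\big(\mathbf 1\{s_o=\sigma\}-m_h(\sigma)\big)Z^s .$$

Let $\mu^\circ,\nu^\circ$ be the unchanged factors of the state outside $S$. For functions $g$ and $Z'>0$ of $x_J$, write $[g\mid Z']$ for the norm of $\nu^\circ\otimes g\Pi$ relative to $\mu^\circ\otimes Z'\Pi$, both marginalized to $O_\omega$. Then
$$\|\nu_\omega\|_{\mu_\omega}=\big[(m_h(\sigma)-m_r(\sigma))Z+N\ \big|\ Z\big]. \tag{9}$$

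Fix a large integer $L$ and put $A_2=A_1e^{\varepsilon_0M(L+1)}$. This allows for the vertices of $S$ and for $ML$ further fresh vertices used in Step 5.

Multiplying the $j$th factor of $\Pi$ by $\xi_{j,b}$ produces exactly the particle $(T^j,b)$. Revealing the open spins of the other subtrees and using the definition of $A$ therefore gives
$$\Big[\prod_{j\in J'}\xi_{j,b_j}\ \Big|\ 1\Big]^2\le A_2\prod_{j\in J'}w_j\qquad(J'\subseteq J). \tag{10}$$
Likewise, revealing all open spins of $T$ gives $[Z\mid Z]^2\le A_2$.

Let $N_j(b)$ be the $\Pi$-average of $N$ over $x_{J\setminus j}$ with $x_j$ set to $b$. Define $Z_j(b)\le B$ in the same way. Then
$$N_j(b)=Z_j(b)\big(\mathbb P(x_o=\sigma\mid T^{-j},x_j=b)-m_h(\sigma)\big).$$
The number $m_h(\sigma)$ is a convex combination of these conditional probabilities, and $\mathbb E_\Pi N=0$. Hence
$$|N_j(b)|\le Ba_j,\qquad N_j(x_j)=\sum_bN_j(b)\,\xi_{j,b}. \tag{11}$$

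Put $N_e=\sum_{j\in e}N_j(x_j)$, and split $N=N^{\rm lin}+H$, where
$$N^{\rm lin}=\sum_sp(s)\sum_eN_e\prod_{e'\ne e}Z^s_{e'} .$$

**Step 4: the remainder has at least two particles.** We have $\mathbb E_\Pi N_e=0$ and $\mathbb E_\Pi Z_e^s=1$. So $N^{\rm lin}$ has the same one-variable averages $N_j$ as $N$, and all one-variable averages of $H$ vanish. Also $|H|\le(1+|J|)B^{|J|}\le(2B)^{|J|}$.

Expand
$$H=\sum_{b\in\Sigma^J}H(b)\prod_{j}\big(p_j(b_j)+\xi_{j,b_j}\big).$$
The constant and linear terms vanish. At most $(q+1)^{|J|}$ products remain. Each has at least two factors $\xi$ and a coefficient bounded by $\max|H|$. Using $Z\ge B^{-|J|}$, (N2) and (10), we get
$$[H\mid Z]^2\le A_2\big(4(q+1)^2B^3\big)^{|J|}\sum_{j\ne j'}w_jw_{j'}. \tag{12}$$

**Step 5: the linear terms are almost orthogonal.** We claim that
$$[N^{\rm lin}\mid Z]^2\le A_2\Big(kq^2B^3\sum_ja_j^2w_j+\frac{C_M}L\Big), \tag{13}$$
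where $C_M$ depends only on $M$ and the model. By (N4), it suffices to prove this bound for each fixed $s$, with $Z^s$ in place of $Z$.

Let $O_e$ be the set of open vertices below $e$. Let $\lambda_e$ and $\lambda'_e$ be the marginals on $O_e$ of $Z_e^s\Pi$ and $N_e\Pi$. Then $\lambda_e$ is a probability measure, $\lambda'_e$ has mass zero, and $|\lambda'_e|\le kB^2\lambda_e$. Terms with $O_e=\varnothing$ vanish and are omitted.

We now manufacture copies of each $O_e$. For each $e$ take $L$ sets of fresh vertices outside $S$, each identified with $O_e$, with all these sets disjoint. Put $c=(\min\pi)^M$. On each set, decompose
$$\pi^{\otimes O_e}=c\lambda_e+(1-c)\tilde\lambda_e,$$
where $\tilde\lambda_e$ is a probability measure. Apply (N4) to these decompositions, and reveal the sets that receive $\tilde\lambda_e$. Counting $O_e$ itself as copy $1$, there are now $n_e\sim1+\mathrm{Bin}(L,c)$ independent copies with law $\lambda_e$.

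Let $v_{e,i}$ be the signed measure that uses $\lambda'_e$ on copy $i$ of $O_e$, the probability laws on all other copies, and the signed measures of the other particles. We must bound $\|\sum_ev_{e,1}\|^2$.

Permuting the copies of any one $O_e$ preserves the reference measure. By (N1), for $e\ne e'$ the inner product $\langle v_{e,i},v_{e',i'}\rangle$ does not depend on $i$ or $i'$. It therefore equals $\langle\bar v_e,\bar v_{e'}\rangle$, where $\bar v_e=n_e^{-1}\sum_iv_{e,i}$. It follows that
$$\Big\|\sum_ev_{e,1}\Big\|^2\le\sum_e\|v_{e,1}\|^2+\Big\|\sum_e\bar v_e\Big\|^2 .$$

To bound $\|v_{e,1}\|$, reveal all copies except $O_e$ itself and use $Z^s_e\ge1/B$. By (11) and the argument for (10),
$$\|v_{e,1}\|^2\le B\Big(\sum_{j\in e}qBa_j\sqrt{A_2w_j}\Big)^2\le A_2\,kq^2B^3\sum_{j\in e}a_j^2w_j .$$

To bound the last term, reveal all copies. What remains is a state without the first particle, with its signed measure multiplied by the scalar
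$$\sum_e\frac1{n_e}\sum_{i=1}^{n_e}\frac{d\lambda'_e}{d\lambda_e}(\text{spins of copy }i\text{ of }O_e).$$
These densities are independent, centred and bounded by $kB^2$. So the last term is at most $A_2k^2B^4\sum_e1/n_e$. There are at most $M$ hyperedges $e$, and $\mathbb E[1/n_e]\le1/(cL)$. This proves (13).

**Step 6: the bound for a regular outcome.** Apply $\|a+b+c\|^2\le3(\|a\|^2+\|b\|^2+\|c\|^2)$ in (9). By (12), (13) and the choice of $C_0$,
$$\|\nu_\omega\|^2_{\mu_\omega}\le A_2\big(\Phi_w(T)+3C_M/L\big).$$

**Step 7: choice of constants.** Combining this with (7) and (8),
$$\|\nu\|^2_\mu\le A_1\Big\{e^{\varepsilon_0M(L+1)}\Big(\mathbb E[\Phi_w(T);\text{regular}]+\frac{3C_M}L\Big)+\mathbb E\big[(e/w_0)^{|S|};\text{irregular}\big]\Big\}.$$

Choose $M$ large, and then $\delta_0$ small. By Step 2 and Cauchy–Schwarz, for large $n$ the last expectation is at most $w_0/8$, and the first is at most $\mathbb E[\Phi_w\mid T_r=\tau]+w_0/8$. Next choose $L$ with $3C_M/L\le w_0/8$.

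For all small $\varepsilon_0$, the expression in braces is then at most $\mathbb E[\Phi_w\mid T_r=\tau]+w_0/2$. By (6), this equals $w(\tau)/2$. Finally choose $\delta$ as in Step 1. ∎

### 3.3 Conclusion

Explore the original model for $r$ rounds from $\{1,\dots,\ell\}$. With probability $1-o(1)$ we find disjoint trees $\tau_1,\dots,\tau_\ell$. Their joint law converges to that of independent copies of $T_r$.

Fix such an outcome $\omega$ and let $\bar\psi=\mathbb E[\psi\mid\omega]$. Let $\mu$ and $\nu$ be the marginals on $O_\omega$ of the posterior and of $(\psi-\bar\psi)$ times the posterior. Applying the definition of the norm to $f-\bar\psi$ shows that every $f$ of degree at most $D$ satisfies
$$\mathbb E[(\psi-f)^2\mid\omega]\ge\operatorname{Var}(\psi\mid\omega)-\|\nu\|^2_\mu .$$

As in Step 4, $\psi-\bar\psi$ is a combination, with bounded coefficients, of nonempty products of the centred root indicators. Reveal the unused blocks and apply Proposition 7. This gives
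$$\|\nu\|_\mu^2\le C_\psi e^{\varepsilon_0|S|}\sum_iw(\tau_i).$$
By Fatou's lemma,
$$\liminf_n\mathrm{MMSE}_{\delta n}(\psi)\ge\mathbb E\Big(\operatorname{Var}(\psi\mid\tau_1,\dots,\tau_\ell)-C_\psi e^{\varepsilon_0|S|}\sum_iw(\tau_i)\Big)_+ .$$
As $\varepsilon_0\downarrow0$, the right side has limit at least $\mathcal E_\psi(Q_{\rm BP}(t))-C_\psi\ell\eta$. Both $t$ and $\eta$ can be arbitrarily small, so (1) follows.

For (2), output the tree posterior mean of $\psi$ when the depth-$h$ neighbourhoods are disjoint trees with at most $D$ labels in total. Otherwise output $0$. This function has degree at most $D$, and its error tends to $\mathcal E_\psi(Q_h)$. Let $h\to\infty$. ∎

## 4. Comparing channels

Let $P=(P_u)$ and $P'=(P'_u)$ be channels with the same finite input set $U$. Assume the $P_u$ have finite mutual $\chi^2$-divergences.

Say that $P'$ *dominates* $P$ if the laws $P'_u$ are linearly independent and the following holds. There are a law $P^0$ and a constant $\Lambda$ such that, for all $u$ and all zero-sum $c$, we have $P'_u\le\Lambda P^0$ and
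$$\Lambda\int\Big(\sum_vc_v\frac{dP_v}{dP_u}\Big)^2dP_u\le\int\Big(\sum_vc_v\frac{dP'_v}{dP^0}\Big)^2dP^0. \tag{14}$$

Taking $P^0$ to be the average of the $P'_u$ and $\Lambda=|U|$ gives a useful special case.

**(D)** A fixed channel with linearly independent laws dominates every channel whose mutual $\chi^2$-divergences are small enough.

**Lemma 8.** Suppose conditionally independent observations come from channels with inputs $\mathbf u=(u_i)$. Replace some of the channels by dominating ones. Then every estimator $f$ has a counterpart $f'$ with
$$\mathbb E'_{\mathbf u}f'=\mathbb E_{\mathbf u}f,\qquad\mathbb E'_{\mathbf u}f'^2\le\mathbb E_{\mathbf u}f^2\qquad\text{for all }\mathbf u .$$
In particular, its mean squared error is no larger. If all channels are replaced, the degree of $f'$ is at most the degree of the function $\mathbf u\mapsto\mathbb E_{\mathbf u}f$.

*Proof.* Consider one channel. Let $\mathcal H\subset L^2(P^0)$ be the space of functions $\sum_vc_v\,dP'_v/dP^0$ with $c$ zero-sum. For $b\in\mathbb R^U$, let $g^0\in\mathcal H$ represent the functional that sends this function to $c\cdot b$.

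Then $\mathbb E'_ug^0-b_u$ does not depend on $u$. Subtracting this constant gives a function $g$ with $\mathbb E'_ug=b_u$ for all $u$. The construction is linear in $b$, so $g=\sum_ub_ug_u$ for some functions $g_u$ with $\sum_ug_u=1$.

Take $b_v=\mathbb E_vf$. Cauchy–Schwarz and (14) give $\|g^0\|^2\le\operatorname{Var}_u(f)/\Lambda$. Thus
$$\operatorname{Var}'_u(g)\le\Lambda\|g^0\|^2\le\operatorname{Var}_u(f).$$
So $f\mapsto\sum_u(\mathbb E_uf)g_u$ preserves means and is a contraction from $L^2(P_u)$ to $L^2(P'_u)$ for every $u$.

Apply this map in each replaced coordinate. If all coordinates are replaced, then $f'=\sum_{\mathbf u}(\mathbb E_{\mathbf u}f)\prod_ig_{u_i}$. The degree bound follows from $\sum_ug_u=1$. ∎

## 5. Proof of Theorem 2

**(a), lower bound.** Take the factor model with $k=2$, $\alpha>\max W$, labels in $\{0,1\}$, and $K(1\mid a,b)=W(a,b)/\alpha$. Its edges labelled $1$ form the block model. Block model polynomials of degree $D$ have degree at most $D$ in the factor model.

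Fix $t'>0$. By Theorem 1, it suffices to show that, for large $\alpha$, the factor model's $Q_+$ is at most the block model's $Q_{\rm BP}(t')$.

Consider the factor tree with hint rate $t$, and the cluster of $1$-edges containing the root. Disclose the spin of every child attached to this cluster by a $0$-edge. The subtrees of these children then become irrelevant. What remains is the block model tree, in which each vertex $v$ also carries its rate-$t$ hint and independent counts
$$\mathrm{Poisson}\big(\pi_b(\alpha-W(x_v,b))\big),\qquad b\in\Sigma .$$
This additional channel has $\chi^2$-divergences $O(t+1/\alpha)$. By (D), a rate-$t'$ hint dominates it when $t$ is small and $\alpha$ is large. Apply Lemma 8 conditionally on the shape, to estimators of each function of $x_o$. This gives the required matrix inequality at every depth.

**(a), upper bound.** Neighbourhoods in the block model converge to the tree. So the error $\mathcal E_\psi(Q_h)$ is approached by functions of the depth-$h$ neighbourhoods that are supported on finitely many labelled forests.

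The indicator of one such forest is a constant times a sum over its rooted embeddings. Each summand is a monomial times $\mathbf 1\{X=0\}$, where $X$ counts the additional edges meeting embedded vertices of depth less than $h$. Replace $\mathbf 1\{X=0\}$ by the polynomial $\sum_{i\le m}(-1)^i\binom Xi$. The error is at most $2^X\mathbf 1\{X>m\}$.

Let $E$ count the edges meeting vertices within distance $h-1$ of the roots. For embeddings present in the graph, $X\le E$, and their number is bounded by a polynomial in $E$. Each exponential moment of $E$ is bounded uniformly in $n$. Hence the total $L^2$ error tends to $0$ as $m\to\infty$, uniformly in $n$. This proves (2).

**(b).** Revealing spins with probability $\rho'>\rho$ can simulate revealing with probability $\rho$ together with hints at a small rate. So
$$Q_{\rm BP}^{\rho}\preceq Q_+^{\rho}\preceq Q_{\rm BP}^{\rho'} .$$

For $d'>d$, thin the tree for $d'$ by keeping each edge with probability $d/d'$. This gives the tree for $d$. Each vertex also sees its number of discarded children. That count is Poisson with a different mean for each spin, so its laws are linearly independent. By (D) and Lemma 8,
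$$Q^{d}_{\rm BP}\preceq Q_+^d\preceq Q^{d'}_{\rm BP} .$$

In both cases, $Q_+=Q_{\rm BP}$ at every continuity point of the monotone function $\operatorname{tr}Q_{\rm BP}$.

**(c).** Let $P(a,b)=\pi_bW(a,b)/d$, which is self-adjoint on $L^2(\pi)$. With hint rate $t$, put $f=m_h/\pi-1$ and $\kappa_h=\mathbb E\|f\|^2_{L^2(\pi)}$.

Take as reference law $X\sim\mathrm{Poisson}(d)$ independent child subtrees, with corresponding functions $f_1,\dots,f_X$. Relative to it, the likelihood of $x_o=a$ is
$$\mathcal L(a)=\prod_{i\le X}\big(1+Pf_i(a)\big).$$
Each factor is bounded above and below by positive constants. Let $\bar{\mathcal L}$ be the $\pi$-mean of $\mathcal L$. Accounting for the root's hint,
$$\kappa_{h+1}\le\mathbb E_{\rm ref}\big\|(\mathcal L-\bar{\mathcal L})/\bar{\mathcal L}^{1/2}\big\|^2+Ct .$$

Each $Pf_i$ has $\pi$-mean zero, so expanding the product gives
$$(\mathcal L-\bar{\mathcal L})/\bar{\mathcal L}^{1/2}=\sum_iPf_i+O\Big(C^X\sum_{i\ne i'}\|f_i\|\,\|f_{i'}\|\Big).$$
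Under the reference law, the $f_i$ are independent with $\mathbb Ef_i=0$. Therefore
$$\kappa_{h+1}\le d\lambda^2\kappa_h+C\kappa_h^{3/2}+Ct .$$
Since $\kappa_0=0$ and $d\lambda^2<1$, we get $\sup_h\kappa_h=O(t)$. Hence $Q_+=\pi\pi^\top$ and $\mathcal E_\psi(Q_+)=\operatorname{Var}\psi$. ∎

## 6. Proof of Theorem 3

The map $F_t$ is continuous in $Q$ and in $I$. It is monotone in $Q$: increasing $Q$ increases the form $\mathbb E\,I(cm^\top)$, and the weaker Gaussian channel is obtained from the stronger one by a linear contraction and added noise. Thus $Q^{\rm SE}(t)$ exists and is a fixed point of $F_t$.

**Lemma 9.** Let $k=2$ and
$$K(y\mid a,b)=p(y)\big(1+\alpha^{-1/2}\varphi_y(a,b)\big),$$
where $p$ is a law and $\sum_yp(y)\varphi_y=0$. Suppose that $I(c)=\sum_yp(y)\langle c,\varphi_y\rangle^2$ is invariant under transposition on zero-sum $c$.

If the posteriors of the child subtrees have second moment matrix $Q$, then the root posterior, with hint rate $t$, has second moment matrix $F_t(Q)+o(1)$ as $\alpha\to\infty$. The error is uniform in the law of the child posteriors.

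*Proof.* For a child with posterior $m$, put $\tilde\varphi_y(a)=\sum_b\varphi_y(a,b)m(b)$, transposing $\varphi_y$ if the edge has the other order. The root's log-likelihood vector is a compound Poisson sum with jumps $(\log(1+\alpha^{-1/2}\tilde\varphi_y(a)))_a$.

Put $\Gamma(a,a')=\sum_yp(y)\,\mathbb E\,\tilde\varphi_y(a)\tilde\varphi_y(a')$. Given $x_o=a^*$, Taylor expansion shows that the sum has mean $\Gamma(a,a^*)-\Gamma(a,a)/2$ and covariance $\Gamma$, up to errors $O(\alpha^{-1/2})$. The jumps are uniformly $O(\alpha^{-1/2})$. So the sum is asymptotically Gaussian along any sequence on which $Q$ converges.

For zero-sum $c$ we have $c^\top\Gamma c=\mathbb E\,I(cm^\top)$. The limit is therefore the log-likelihood vector of the Gaussian channel defining $F_t$. The posterior is a bounded continuous function of this vector. Compactness gives uniformity. ∎

Fix $\beta>0$. On zero-sum $c$, write
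$$I(c)+\beta|c|^2=\sum_{l=1}^{l_0}\langle c,\phi_l\rangle^2 .$$
Use the channel of Lemma 9 with labels $y=(l,\pm)$, uniform $p$, and $\varphi_{(l,\pm)}=\pm\sqrt{l_0}\,\phi_l$.

View this sparse model as a channel on each pair $i<j$, whose output is either "no edge" or an order and a label. Let $P^0$ be the output law when $\varphi=0$. Then we may take $\Lambda=1+O(\alpha^{-1/2})$, and the right side of (14) equals $(I(c)+\beta|c|^2)/n$.

By (3), the sparse channel dominates $P^n$ for large $\alpha$ and $n$. By Lemma 8, the dense $\mathrm{MMSE}_D$ is at least the sparse one. It remains to bound $Q_+$ for the sparse model.

Fix $t\in(0,1/2)$ and let $Q^\circ=Q^{\rm SE}(2t)$. Since $F_t$ is affine in $t$,
$$Q^\circ-F_t(Q^\circ)=t\big(F_1(Q^\circ)-F_0(Q^\circ)\big).$$
By (5), this matrix is positive definite on $\mathbf 1^\perp$.

By Lemma 9, the sparse tree with hint rate $t$ satisfies $Q_{h+1}=F_t(Q_h)+E_h$. Here $E_h\mathbf 1=0$, and $\sup_h\|E_h\|$ is arbitrarily small if $\beta$ is small and $\alpha$ is large. Monotonicity and induction now give $Q_h\preceq Q^\circ$ for all $h$.

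So the sparse model has $Q_+\preceq Q^{\rm SE}(2t)$. Take $t$ small and apply Theorem 1. ∎

## 7. Proof of Theorem 4

### 7.1 Lower bound

Condition (3) holds with
$$I(c)=\theta^2q\sum_y\Big(\sum_{a-b=y}c_{ab}\Big)^2 .$$
Put $Q[s]=(1-s)\mathbf 1\mathbf 1^\top/q^2+s\,\mathrm{Id}/q$. This is the joint law of two uniform spins that are set equal with probability $s$ and are otherwise independent. It follows that
$$\sum_y\mathcal E_{\mathbf 1\{x_1-x_2=y\}}(Q[s])=(1-1/q)(1-s^2). \tag{15}$$

For $Q=Q[s]$ we have $\mathbb E\,I(cm^\top)=\theta^2qs|c|^2$. By symmetry, $F_0(Q[s])=Q[\mathcal S(\theta^2s)]$, and $F_t(Q[s])=Q[s']$ for some $s'\le\mathcal S(\theta^2s)+t$.

If $\mathcal S(\theta^2s)<s$, monotonicity gives $Q^{\rm SE}(t)\preceq Q[s]$ for small $t$. Hence $Q_+^{\rm SE}\preceq Q[s_*(\theta)]$. Theorem 3 and (15) give the lower bound.

### 7.2 Upper bound

If $s_*(\theta)=0$, a constant estimator suffices. Otherwise continuity at $\theta$ forces $\theta>1$. Fix $1<\theta''<\theta'<\theta$, and let $\chi(u)=e^{2\pi iu/q}$. Below, Gaussian variables are standard complex if $q\ge3$ and standard real if $q=2$.

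**Step 1: an auxiliary experiment.** Consider two channels with input $u=x_i-x_j$.

* The *sparse channel* outputs "no edge" with probability $1-\alpha/n$. Otherwise it outputs $u$ with probability $\theta'/\sqrt\alpha$, and a uniform element with the remaining probability.
* The *Gaussian channel* outputs $H_{ij}=\theta'\chi(u)/n+g_{ij}/\sqrt n$. We set $H_{ji}=\overline{H_{ij}}$.

For both, the integral on the left of (14) is at most $(1+o(1))\theta'^2q|c|^2/n$ as $\alpha,n\to\infty$. For the Gaussian channel this follows from Parseval's identity. For the actual observation channel with $P^0$ uniform, the right side is $\theta^2q|c|^2/n$ and $\Lambda=1+o(1)$. So the actual channel dominates both.

In the auxiliary experiment, we explore for $h$ rounds from $\{1,2\}$ using the sparse channel. We then observe all pairs inside the remaining open set through the Gaussian channel. Each pair is observed once, through a channel determined by earlier outputs.

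Given an estimator $f$ in this experiment, apply Lemma 8 to the Gaussian observations, separately for each exploration history. Then apply it to the sparse observations one at a time, from last to first, conditionally on the earlier history. We obtain an estimator $f'$ in the actual model, with the same conditional means and no larger error.

The actual channel matrix is invertible, so $f'$ is determined by these means and equals $\sum_{\mathbf u}(\mathbb E_{\mathbf u}f)\prod g_{u_{ij}}$. Its degree is at most that of $\mathbf u\mapsto\mathbb E_{\mathbf u}f$. The sparse graph is independent of $\mathbf u$. It therefore suffices to build an $f$ that has degree $O(\log n)$ for each value of that graph.

**Step 2: BP from weak information at the leaves.** Let $\kappa=\sqrt{\theta'^2-1}$. Suppose first that at each depth-$h$ vertex $a$ we could observe
$$\kappa\chi(x_a)+g_a, \tag{16}$$
with independent Gaussian noise. These $q$ laws are linearly independent. So the leaf posteriors have second moment matrix $\succeq Q[s_0]$ for some $s_0>0$.

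Put $s_{i+1}=\mathcal S(\theta'^2s_i)$. Since $\mathcal S(\theta''^2s)\ge s$ for $s\le s_*(\theta'')$, we have
$$s_{i+1}\ge\min\{(\theta'/\theta'')^2s_i,\ s_*(\theta'')\}.$$
Choose $h$ with $s_h\ge s_*(\theta'')$, and then take $\alpha$ large. By Lemma 9 and (15), the posterior mean given the two trees and (16) has error at most
$$(1-1/q)\big(1-s_*(\theta'')^2\big)+\varepsilon .$$
We output $0$ unless the exploration gives two disjoint trees of bounded size. A large size bound adds at most $\varepsilon$ to the error.

**Step 3: producing the leaf observations.** Set aside $N$ open *helper* vertices outside the trees, where $N$ is a large constant. Let $V$ be the remaining $n-O(1)$ vertices outside the trees.

After adding an independent diagonal, the Gaussian observations on $V$ form the matrix
$$H_V=\theta'\chi(x_V)\chi(x_V)^*/n+\Xi,$$
where $\Xi$ is a GUE matrix, or a GOE matrix if $q=2$. The extra randomness can be averaged out at the end.

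Let $\hat\lambda,\hat v$ be the top eigenvalue and unit eigenvector of $H_V$. Give $\hat v$ a uniform random phase, or a uniform sign if $q=2$. The spiked Wigner theorem ([BGN]; see [CK, Theorem 1.2]) states that, in probability,
$$\hat\lambda\to\theta'+1/\theta',\qquad|\chi(x_V)^*\hat v|^2/n\to1-\theta'^{-2}.$$
Also $\|\Xi\|\to2$ in probability.

For each leaf or helper $a$, let $H_a=(H_{av})_{v\in V}$ be its row. Then, exactly,
$$\zeta_a:=\sqrt n\,H_a\hat v=\kappa_ne^{i\phi}\chi(x_a)+g_a .$$
Here $\kappa_n$ is bounded and tends to $\kappa$ in probability, and $e^{i\phi}$ is a uniform phase or sign. The pair $(\kappa_n,\phi)$ and the Gaussians $g_a$ are mutually independent. They are also independent of the spins and labels of the trees and helpers.

Consider the limiting experiment, with $\kappa_n=\kappa$. For $q\ge3$, the average of $\zeta_a^q$ over the helpers tends to $\kappa^qe^{iq\phi}$ as $N\to\infty$. So we can remove $e^{i\phi}$, to any desired accuracy, up to a $q$th root of unity. For $q=2$ it already is such a root.

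A root of unity amounts to a common shift of all spins. Such a shift changes neither the target nor the law of the tree labels. The estimator of Step 2 is bounded and continuous in (16). Hence, for large $N$, a bounded function of the tree data and $\zeta$ matches its error to within $\varepsilon$.

For each of the finitely many values of the tree data, approximate this function in $L^2$ by a polynomial in $\zeta,\bar\zeta$. This is possible because $\zeta$ has Gaussian tails. Then average over a global phase, or sign. By Jensen's inequality this does not increase the error. The result is a fixed polynomial in the products
$$\zeta_a\bar\zeta_b=nH_a\hat v\hat v^*H_b^* .$$
Its error at finite $n$ converges to its error in the limiting experiment.

**Step 4: replacing the eigenvector by a matrix power.** Put $\lambda_n=\mathbb E\hat\lambda$ and $L=\lceil C\log n\rceil$. By interlacing,
$$\big\|(H_V/\lambda_n)^L-(\hat\lambda/\lambda_n)^L\hat v\hat v^*\big\|\le(\|\Xi\|/\lambda_n)^L .$$
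Both $\hat\lambda$ and $\|\Xi\|$ have Gaussian concentration at scale $n^{-1/2}$, and $\lambda_n\to\theta'+1/\theta'>2$. So for large $C$ and every fixed $p$, the right side is $O(n^{-2})$ in $p$th mean, and $(\hat\lambda/\lambda_n)^L\to1$ in $p$th mean.

The norms $|H_a|$ and the variables $\zeta_a$ have bounded moments. Hence
$$nH_a(H_V/\lambda_n)^LH_b^*-\zeta_a\bar\zeta_b\longrightarrow0$$
in every $p$th mean. Substituting gives an estimator of degree $O(\log n)$ with the same limiting error. Let $\varepsilon\downarrow0$ and $\theta''\uparrow\theta$. ∎

### 7.3 Comparison with spectral algorithms

Let $\theta>1$. By [CK, Theorems 1.8 and 1.11], the entrywise spectral estimators behave like functions of Gaussian observations of $x_1$ and $x_2$. Even with all frequencies, these observations have parameter $\gamma=\theta^2-1$. Their squared error is therefore at least $(1-1/q)(1-\mathcal S(\theta^2-1)^2)$.

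The posterior mean strictly beats the best linear estimator, so $\mathcal S(\gamma)>\gamma/(1+\gamma)$ for $\gamma>0$. This gives $\mathcal S(\theta^2s)>s$ for $0<s\le1-\theta^{-2}$. Hence $s_*>1-\theta^{-2}$, and
$$s_*=\mathcal S(\theta^2s_*)>\mathcal S(\theta^2-1).$$
Thus no choice of frequencies or entrywise rounding attains the value in Theorem 4.

## References

[BGN] F. Benaych-Georges, R. R. Nadakuditi. The eigenvalues and eigenvectors of finite, low rank perturbations of large random matrices. *Adv. Math.* 227 (2011).

[CK] S. Chen, D. Kunisky. Universal entrywise eigenvector fluctuations in delocalized spiked matrix models and asymptotics of rounded spectral algorithms. arXiv:2512.11785.

[DHSS] J. Ding, Y. Hua, L. Slot, D. Steurer. Low-degree evidence for computational transition of recovery rate in stochastic block model. NeurIPS 2025.

[DKMZ] A. Decelle, F. Krzakala, C. Moore, L. Zdeborová. Asymptotic analysis of the stochastic block model for modular networks and its algorithmic applications. *Phys. Rev. E* 84 (2011).

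[FJSW] D. Fu, C. Jones, Y. Sohn, A. S. Wein. Degree-$o(n)$ optimality of approximate message passing. arXiv:2611.35830.

[HS] S. B. Hopkins, D. Steurer. Efficient Bayesian estimation from few samples: community detection and related problems. FOCS 2017.

[KBK] A. Kireeva, A. S. Bandeira, D. Kunisky. Computational lower bounds for multi-frequency group synchronization. *Appl. Comput. Harmon. Anal.* 84 (2026).

[Ku] D. Kunisky. Low coordinate degree algorithms II: categorical signals and generalized stochastic block models. COLT 2025.

[Li1] Z. Li. Almost sharp equivalence between approximate message passing and low-degree polynomials. arXiv:2609.06988.

[Li2] Z. Li. Improved computational lower bound of estimation for multi-frequency group synchronization. arXiv:2601.20522.

[LKZ] T. Lesieur, F. Krzakala, L. Zdeborová. MMSE of probabilistic low-rank matrix estimation: universality with respect to the output channel. arXiv:1507.03857.

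[MNS] E. Mossel, J. Neeman, A. Sly. Belief propagation, robust reconstruction and optimal recovery of block models. *Ann. Appl. Probab.* 26 (2016).

[Mo] A. Montanari. Estimating random variables from random sparse observations. *Eur. Trans. Telecommun.* 19 (2008).

[MW] A. Montanari, A. S. Wein. Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation. arXiv:2212.06996.

[PWBM] A. Perry, A. S. Wein, A. S. Bandeira, A. Moitra. Message-passing algorithms for synchronization problems over compact groups. *Comm. Pure Appl. Math.* 71 (2018).

[ScW] T. Schramm, A. S. Wein. Computational barriers to estimation from low-degree polynomials. *Ann. Statist.* 50 (2022).

[SoW] Y. Sohn, A. S. Wein. Sharp phase transitions in estimation with low-degree polynomials. arXiv:2502.14407.
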